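\documentclass[a4paper]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[textwidth=14cm,hcentering]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem*{IA}{Theorem \ref{mainK2}}
\newtheorem*{IB}{Theorem \ref{mainintegral}}
\newtheorem*{IC}{Theorem \ref{mainpadic}}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{cons}[theo]{Construction}
\newtheorem{example}[theo]{Example}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\Jj}{\mathcal{J}}
\newcommand{\Car}{\mathsf{C}}
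\newcommand{\e}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Fr}{\mathrm{Fr}}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\dv}{div}

\title[Tate classes and deformation quantization]{Tate classes, roots of unity and deformation quantization with integral coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We use the action of Frobenius on differential forms to construct deformation quantizations with integral and torsion coefficients, to all orders. Over any commutative ring containing $1/2$, a smooth affine scheme whose symplectic form comes from $K_2$ has a star product. Over $\Z[1/2]$ this star product is an integral form of Fedosov's quantization in the parameter $q=e^\hbar$. Its $p$-adic completion is canonical and carries a quantum Frobenius map at every root of unity of $p$-power order. In odd characteristic we obtain local quantizations of all symplectic forms fixed by the Cartier operator, a case left open by Bezrukavnikov and Kaledin.
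\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A \textit{deformation quantization} of a Poisson algebra is a formal associative deformation whose commutator is given, to first order, by the Poisson bracket. Quantizations were constructed for symplectic manifolds by De Wilde and Lecomte \cite{DWL} and by Fedosov \cite{Fed}, and for all Poisson manifolds by Kontsevich \cite{Kon}. Fedosov's method also applies to smooth affine symplectic varieties in characteristic zero \cite{BK04}. The problem makes sense over any commutative ring, but these solutions involve arbitrarily large denominators.

Two approaches to torsion coefficients have been proposed. Cirici and Horel \cite{CH} use the eigenvalues of Frobenius to prove formality results modulo a prime, in particular for the little disks operad, and they suggest deformation quantization with torsion coefficients as an application. Their results hold in a range bounded in terms of the prime, and they show that for this operad a bound is unavoidable. Bezrukavnikov and Kaledin \cite{BK08} work to all orders in characteristic $p$, with quantizations in which $p$-th powers lift to the center. This forces the symplectic form $\omega$ to be killed by the Cartier operator $\Car$. They observe that $\Car\omega=\omega$ is the natural condition in other geometric situations. They ask for a parallel theory in that case, and for a theory which also accounts for liftings to characteristic zero \cite[Introduction and Section 1.3]{BK08}.

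In this paper we give such a theory. The hypothesis is a purity condition on the symplectic form. A lift of Frobenius $\varphi$ acts on the form $\dlog x\wedge\dlog y$ by $p^2$, up to $p^2$ times an exact form. We say that a closed $2$-form $\omega$ on a smooth $p$-adic algebra is a \textit{Tate form} if it behaves in the same way:
\[\omega-p^{-2}\varphi^*\omega=d\eta\quad\text{for some integral $1$-form }\eta.\]
The form $\dlog\kappa$ attached to a class $\kappa$ in $K_2$ is a Tate form at every odd prime. We prove that this condition removes the denominators from deformation quantization, at all orders.

The mechanism is visible on a two-dimensional torus. The Moyal product in the coordinates $\log x,\log y$ satisfies $y\star x=e^\hbar x\star y$. It has denominators as a series in $\hbar$ and none as a series in $q-1$, where $q=e^\hbar$, once $2$ is inverted. The change of coordinates $y\mapsto y(1-x)$ has the dilogarithm $W$ as its generating function, up to sign. Over $\Q$ it can be quantized by conjugating with $e^{W/\hbar}$. This brings the denominators back, but they disappear if $e^{W/\hbar}$ is replaced with the quantum dilogarithm. The only property of $W$ needed for such a replacement is that $W-p^{-2}\varphi(W)$ is integral. For an arbitrary Tate symplectic form, we find Darboux coordinates on a suitable flat cover such that all transitions have generating functions with this property. The quantized transitions are then determined, up to limits of inner automorphisms, by their action on the center at roots of unity. This is enough to glue.

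\medskip

We now state our results. The most general one is the following.

\begin{IA}
Let $R$ be a commutative ring in which $2$ is invertible and let $A$ be a smooth $R$-algebra. Let $\kappa\in K_2(A)$ and assume that $\omega=\dlog\kappa\in\Omega^2_{A/R}$ is symplectic. Then $(A,\omega)$ has a star product over $R[[q-1]]$.
\end{IA}

For instance, $\omega$ may be any non-degenerate form $\sum\dlog f_i\wedge\dlog g_i$, with any number of terms. The scheme need not be rational or have Darboux coordinates, and $R$ may be $\F_p$ or $\Z/p^m$. The theorem is deduced from an integrality property of Fedosov's quantization.

\begin{IB}
Let $S$ be a smooth $\Z[1/2]$-algebra, let $A$ be a smooth $S$-algebra and let $\omega\in\Omega^2_{A/S}$ be a symplectic form which is a Tate form at every odd prime. Then the Fedosov star product of $A\otimes\Q$, with $\hbar=\log q$, is equivalent to a star product defined on $A[[q-1]]$.
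\end{IB}

At a single odd prime the result is more precise. Let $A$ be a smooth $p$-adic algebra and let $\zeta_r$ be a root of unity of order $p^r$. A \textit{cyclotomic quantization} is a star product on $A[[q-1]]$ together with, for each $r\geq1$, a homomorphism from $A$ to the center of its specialization at $q=\zeta_r$, lifting the $p^r$-th power map. These data are required to be locally those of a quantum torus in Darboux coordinates (Definition \ref{defcyc}).

\begin{IC}
Let $\omega$ be a Tate symplectic form on $A$, with a chosen form $\eta$ as above. Then $(A,\omega,\eta)$ has a cyclotomic quantization, which is unique up to equivalence.
\end{IC}

These quantizations glue on a separated smooth formal scheme with a Tate symplectic structure, provided that its special fiber $X_0$ satisfies $H^1(X_0,d\Oo)=H^2(X_0,d\Oo)=0$ (Theorem \ref{mainglobal}). This includes all proper ordinary special fibers. In characteristic $p$, we deduce that every symplectic form with $\Car\omega=\omega$ is Zariski locally quantizable (Corollary \ref{corolog}). Conversely, the equation $\Car\omega=\omega$ is forced by the existence of the central homomorphism at $\zeta_1$ (Proposition \ref{converse}). We do not treat the prime $2$, nor Poisson structures other than families of symplectic ones.

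We end with some related work. The relation between $K_2$ and quantization in the parameter $q$ is not new. Fock and Goncharov \cite{FG} quantize cluster varieties, and construct quantum Frobenius maps for them, by means of explicit quantum dilogarithms. A $K_2$ criterion for quantizing curves is proposed by Gukov and Su\l kowski \cite{GS}. Kontsevich and Soibelman \cite[Section 6]{KS} introduce admissible series and relate their classical limits to $K_2$. Garoufalidis, Scholze, Wheeler and Zagier \cite{GSWZ} study such series near roots of unity using Dwork's lemma. The wave functions of Section \ref{SecDifference} are modelled on these two works. The idea of controlling automorphisms of a quantum algebra through large centers is used by Belov-Kanel and Kontsevich \cite{BKK}, and $q$-difference operators on framed algebras appear in \cite{Sch}. To our knowledge, no existence theorem for general $K_2$-symplectic forms with integral or torsion coefficients was available. For locally exact forms in characteristic $p$, the theory of \cite{BK08} is developed further in \cite{BKTV}. The arithmetic of the coefficients of Kontsevich's star product is studied in \cite{BPP}.

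\subsection*{Outline of the paper}
Section \ref{SecCharts} introduces the covers that we use and a group of automorphisms with good descent properties. In Section \ref{SecTate} we show that classes in $K_2$ give Tate forms and we prove a Darboux theorem. Section \ref{SecDifference} contains an existence and a uniqueness result for rank one $q$-difference equations. They are applied in Section \ref{SecChange} to quantize changes of chart. The main results are proved in Section \ref{SecPadic} in the $p$-adic case and in Section \ref{SecIntegral} in the integral case.

\subsection*{Notation}
We write $\e=q-1$ and $\hbar=\log q$. Until Section \ref{SecIntegral} we fix an odd prime $p$ and a perfect field $\kk$ of characteristic $p$. We denote by $S$ the $p$-adic completion of a smooth $W(\kk)$-algebra and by $A$ the $p$-adic completion of a smooth $S$-algebra of relative dimension $d=2n\geq2$. We fix compatible lifts of Frobenius $\varphi$ on $S$ and $A$. All other lifts of Frobenius are assumed to extend that of $S$. Differential forms and differential operators are continuous and relative to $S$, and the latter include divided powers of derivations. The Poisson bracket of a symplectic form is normalized by $\iota_{\{f,-\}}\omega=df$.

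\section{Charts and descent}\label{SecCharts}

In this section we describe the algebras on which Darboux coordinates will be constructed, and we prove the descent statements that allow us to return to $A$.

\subsection{Covers}

\begin{defi}
A morphism $B\to B'$ of $p$-complete and $p$-torsion free rings is an \textit{extension} if $B/p\to B'/p$ is flat and its relative Frobenius is an isomorphism. It is a \textit{cover} if moreover $B/p\to B'/p$ is faithfully flat.
\end{defi}

Extensions are stable under composition and completed base change, and they include completed étale maps. The cotangent complex of $B/p\to B'/p$ vanishes, because the map induced by the relative Frobenius is both zero and an isomorphism. Hence $B/p^m\to B'/p^m$ is flat and formally étale for all $m$.

From now on $B$ denotes an extension of $A$. The map $\varphi$, the de Rham differential and all polydifferential operators extend uniquely from $A$ to $B$. We write $\Omega^j(B)=B\otimes_A\Omega^j(A)$, and $\Diff(B)=B\otimes_A\Diff(A)$ for the differential operators that kill $1$. We denote by
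\[E(B)=\varprojlim_m d(B/p^m)\subset\Omega^1(B)\]
the closure of the group of exact $1$-forms.

For a cover $B\to B'$, let $B'_{[j]}$ be the completed tensor product over $B$ of $j+1$ copies of $B'$. We call a functor $M$ with values in abelian groups \textit{acyclic} if the \v Cech complex
\[0\to M(B)\to M(B'_{[0]})\xrightarrow{\delta}M(B'_{[1]})\xrightarrow{\delta}\cdots\]
is exact for every cover.

\begin{lemm}\label{acyclic}
The functors $E$ and $B\mapsto B\otimes_AP$, for $P$ a finite projective $A$-module, are acyclic. The same holds for $\Diff$, for polydifferential operators, and for all these functors with $p$ inverted.
\end{lemm}

\begin{proof}
The map $A\otimes_{\varphi^m,A}B\to B$ sending $f\otimes g$ to $f\varphi^m(g)$ is an isomorphism modulo $p$, hence modulo $p^m$ by flatness. Modulo $p^m$ the differential $d$ is linear over the image of $\varphi^m$. By flatness again,
\begin{equation}\label{coherent}
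d(B/p^m)=d(A/p^m)\otimes_{\varphi^m,A}B.
\end{equation}
This functor is acyclic by faithfully flat descent, and so is $B/p^m\otimes_AP$. In both cases the transition maps are surjective, so we may pass to the limit over $m$. The remaining functors are filtered colimits of the previous ones.
\end{proof}

\subsection{Charts}

A \textit{chart} of $B$ is a family of units $z=(z_1,\dots,z_d)$ such that the forms $\dlog z_i$ are a basis of $\Omega^1(B)$. Since $B/p^m$ is formally smooth over $S/p^m$, it is then formally étale over $S/p^m[z^{\pm1}]$. Let $\theta_i=z_i\partial/\partial z_i$. The operators $\binom{\theta}{I}=\prod_i\binom{\theta_i}{I_i}$ form a basis of the differential operators on $B$. This has a consequence that we will use repeatedly.

\begin{rem}[Testing on monomials]\label{monomials}
Let $P$ be a polynomial in $d$ variables with coefficients in $B[1/p]$. There is a unique differential operator on $B[1/p]$ sending $z^u$ to $P(u)z^u$ for all $u\in\Z^d$, and it is integral if and only if $P(\Z^d)\subset B$. The same holds for polydifferential operators, and a different chart may be used in each argument. Identities between integral operators can be tested on monomials modulo each $p^m$. They can therefore also be tested on monomials for $p$-adically convergent sums of such operators.
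\end{rem}

Let $\varphi_z$ be the lift of Frobenius with $\varphi_z(z_i)=z_i^p$. It satisfies $\theta_i\varphi_z=p\varphi_z\theta_i$. For $u\in\Z_p^d$ let
\[\sigma^u=q^{u\cdot\theta}=\sum_j\binom{u\cdot\theta}{j}\e^j\]
be the automorphism of $B[[\e]]$ that multiplies $z_i$ by $q^{u_i}$. By Mahler's theorem, $f(\theta)$ is defined for every continuous function $f:\Z_p^d\to\Z_p$. Characteristic functions give a decomposition
\begin{equation}\label{grading}
B=\bigoplus_{v\in(\Z/p^r)^d}B_v,\qquad \sigma^u=q^{u\cdot v}\ \text{ on $B_v$ modulo }q^{p^r}-1,
\end{equation}
and $\varphi_z^r(B)\subset B_0$. We write $B[\zeta_r]$ for $B\otimes_{\Z_p}\Z_p[\zeta_r]$, where $\zeta_0=1$, $\zeta_1\neq1$ and $\zeta_{r+1}^p=\zeta_r$. A series $f\in B[[\e]]$ has a value $f(\zeta_r)\in B[\zeta_r]$ at $q=\zeta_r$.

\subsection{Approximately inner automorphisms}

Fix a symplectic form $\omega$ on $A$. A \textit{star product} on $B$ is an associative product on $B[[\e]]$, with unit $1$, of the form
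\[f\star g=fg+\tfrac{\e}{2}\{f,g\}+\sum_{i\geq2}\e^iD_i(f,g),\]
where the $D_i$ are bidifferential operators. An \textit{equivalence} is an isomorphism of star products of the form $\id+\sum_{i\geq2}\e^i\tau_i$ with $\tau_i\in\Diff(B)$. We add the word \textit{rational} when coefficients in $B[1/p]$ are allowed. If a rational self-equivalence $\gamma$ is the identity modulo $\e^i$, then $\gamma_i$ is a derivation. We call $\iota_{\gamma_i}\omega$ the \textit{leading form} of $\gamma$ in degree $i$.

Limits of series in $\e$ are taken coefficientwise for the $p$-adic topology. A sequence of series is \textit{bounded} if each coefficient has bounded denominators. We write $\Ad(b)f=b\star f\star b^{-1}$. The order of each coefficient of $\Ad(b)$ is bounded independently of $b$.

\begin{defi}
Let $\star$ be a star product on $B$ and $1\leq k\leq\infty$. We denote by $G_k(B)$ the group of rational self-equivalences of $\star$ which, modulo each power of $\e$, are the limit of $\Ad(b_j)$ for a bounded sequence
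\[b_j\in1+\e B[[\e]]+\e^kB[1/p][[\e]].\]
The last summand is omitted for $k=\infty$.
\end{defi}

Elements of $G_k$ are integral modulo $\e^k$. Finite values of $k$ are only needed in Section \ref{SecIntegral}.

\begin{lemm}\label{torsor}
Let $\star$ be a star product on $B$ and let $B\to B'$ be a cover.
\begin{enumerate}
\item For $i\geq2$, the set of leading forms in degree $i$ of elements of $G_k(B)$ is $E(B)$ if $i\leq k$, and $E(B)[1/p]$ if $i>k$.
\item A rational self-equivalence of $\star$ which lies in $G_k(B')$ lies in $G_k(B)$.
\item Let $\star'$ be a rational star product on $B$ and let $U:\star'\to\star$ be a rational equivalence over $B'$. Assume that its two pullbacks to $B'_{[1]}$ differ by an element of $G_k(B'_{[1]})$. Then there is $\gamma\in G_k(B')$ such that $\gamma U$ is defined over $B$.
\end{enumerate}
\end{lemm}

\begin{proof}
The leading form of $\Ad(1+\e^{i-1}g)$ in degree $i$ is $dg$. The commutator with $g$ involves only derivatives of $g$ of positive order. Hence $\Ad(1+\e^{i-1}g_j)$ tends to the identity if $g_j$ is bounded and $dg_j\to0$.

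An element of $E(B)$ is a sum $\sum dg_j$ with $g_j\in B$ and $dg_j\to0$. It is the leading form of the convergent product $\prod_j\Ad(1+\e^{i-1}g_j)$. For $i>k$ we may multiply all the $g_j$ by a fixed power of $1/p$. Conversely, let $\gamma=\lim\Ad(b_j)$ modulo $\e^{i+1}$ be the identity modulo $\e^i$. Write
\[b_j=(1+\e g_{j,1})\star(1+\e^2g_{j,2})\star\cdots.\]
Each sequence $(g_{j,l})_j$ is bounded, and it is integral if $l<k$. If $i>2$, then $dg_{j,1}\to0$, so the first factor can be removed without changing the limit. Continuing in this way, we find that the leading form of $\gamma$ is $\lim_jdg_{j,i-1}$. This proves (1).

In (2), the leading form is defined over $B$. By (1) and Lemma \ref{acyclic} it is the leading form of an element of $G_k(B)$. We divide by this element and repeat. In (3), the ratio of the two pullbacks is a \v Cech cocycle with values in $G_k$. Its leading form is a cocycle with values in $E$ or $E[1/p]$, hence a coboundary. By (1) we can modify $U$ so that this leading form vanishes. The process converges $\e$-adically to an equivalence with equal pullbacks, which descends by Lemma \ref{acyclic}.
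\end{proof}

\section{Tate forms}\label{SecTate}

In this section we relate Tate forms to $K_2$ and show that Tate symplectic forms have multiplicative Darboux coordinates on a cover.

\begin{defi}
A \textit{Tate form} on $A$ is a closed $2$-form $\omega$ for which there is $\eta\in\Omega^1(A)$ with $d\eta=\omega-p^{-2}\varphi^*\omega$. We always assume that the class of $\eta$ modulo $E(A)$ has been chosen.
\end{defi}

\subsection{Symbols}

The following is a version of the syntomic symbol map of Kato \cite{Kato}. We include proofs of the two properties that we need.

\begin{cons}
Let $\varphi$ be any lift of Frobenius on $B$. For a unit $f$ put
\[\ell(f)=\frac1p\log\frac{f^p}{\varphi(f)}\in B.\]
The map $\ell$ is a homomorphism and $d\ell(f)=\dlog f-p^{-1}\varphi^*\dlog f$. Define additive maps on $\bigwedge^2B^\times$ by $\dlog(f\wedge g)=\dlog f\wedge\dlog g$ and
\begin{equation}\label{symbol}
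\eta_\varphi(f\wedge g)=\ell(f)\dlog g-\ell(g)\dlog f-\tfrac12\big(\ell(f)\,d\ell(g)-\ell(g)\,d\ell(f)\big).
\end{equation}
Then $d\eta_\varphi(\xi)=(1-p^{-2}\varphi^*)\dlog\xi$ for all $\xi\in\bigwedge^2B^\times$.
\end{cons}

\begin{lemm}\label{changeFrob}
Assume that $B$ has a chart and let $\varphi,\varphi'$ be two lifts of Frobenius. There is an additive map $K:\Omega^2(B)\to\Omega^1(B)$, compatible with extensions, such that $dK\omega=p^{-2}(\varphi'^*-\varphi^*)\omega$ for closed $\omega$, and such that
\[\eta_{\varphi'}(\xi)-\eta_\varphi(\xi)+K(\dlog\xi)\]
is exact for all $\xi\in\bigwedge^2B^\times$.
\end{lemm}

\begin{proof}
Write $\varphi'(z_i)=\varphi(z_i)e^{pv_i}$. The homomorphisms
\[\varphi_t(f)=\sum_I\frac{(ptv)^I}{I!}\varphi(\theta^If)\]
interpolate between $\varphi_0=\varphi$ and $\varphi_1=\varphi'$. Put $K\omega=p^{-2}\int_0^1\iota_{\partial_t}\varphi_t^*\omega\,dt$, where the pullback includes the $dt$ component. We have $\varphi_t^*\dlog z_i=\varphi^*\dlog z_i+p\,d(tv_i)$. So the terms of $K\omega$ with $|I|=N$ are multiples of $p^N/(N+2)!$. As $p$ is odd, these numbers are integral and tend to zero. The formula for $dK\omega$ is Cartan's homotopy formula.

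Define $\ell_t$ and $\tilde\eta$ as above, using $\varphi_t$ and the differential that includes $dt$. Then $d\tilde\eta(\xi)=(1-p^{-2}\varphi_t^*)\dlog\xi$. For $\xi=f\wedge g$, the homotopy formula shows that the form in the statement is the differential of
\[-\tfrac12\int_0^1\big(\ell_t(f)\,\partial_t\ell_t(g)-\ell_t(g)\,\partial_t\ell_t(f)\big)dt.\]
For $N\geq1$, the coefficient of $t^N$ in $\ell_t(f)$ is a multiple of $p^{N-1}/N!$. The integral is therefore a convergent sum of multiples of $p^{N-1}/N!$ with $N\geq1$ and of $p^{N-2}/N!$ with $N\geq2$. It lies in $B$.
\end{proof}

\begin{prop}\label{K2Tate}
For $\kappa\in K_2(A)$, the form $\dlog\kappa$ is a Tate form, with a preferred choice of $\eta$ modulo $E(A)$.
\end{prop}

\begin{proof}
We first show that $\eta_\varphi(f\wedge(1-f))$ is exact when $f$ and $1-f$ are units. We apply the homotopy argument above to the path $\varphi_t(f)=f^pe^{-pt\ell(f)}$, $\varphi_t(1-f)=1-\varphi_t(f)$. The $2$-form vanishes identically along this path. We are reduced to $t=0$, where we find
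\[-\frac1p\log\frac{(1-f)^p}{1-f^p}\,\dlog f=dL(f),\qquad L(T)=\lim_m\frac{1}{1-T^{p^m}}\sum_{0<j<p^m,\ p\nmid j}\frac{T^j}{j^2}.\]
Here $L$ is the modified dilogarithm of \cite{Col}. The limit exists in the completion of $\Z_p[T,(1-T)^{-1}]$, and the identity is checked by expanding at $T=0$.

The group $K_2$ of a local ring with infinite residue field is generated by symbols, subject to bilinearity and the Steinberg relation \cite{vdK}. Thus $\eta_\varphi$ defines a map from the étale sheaf associated with $K_2$ to the sheaf $\Omega^1/(p^m\Omega^1+d\Oo)$. By \eqref{coherent} the latter is quasi-coherent through $\varphi^m$, so its global sections are $\Omega^1(A)/(p^m\Omega^1(A)+dA)$. In the limit, $\kappa$ gives an element $\eta$ of $\Omega^1(A)/E(A)$. The equation for $d\eta$ holds locally modulo every $p^m$, hence it holds.
\end{proof}

\subsection{Darboux charts}

Let $(\omega,\eta)$ be a Tate symplectic form on $A$. For a chart $z=(x_1,\dots,x_n,y_1,\dots,y_n)$ we write $\xi_z=\sum_ix_i\wedge y_i$.

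\begin{defi}
A chart $z$ of $B$ is a \textit{Darboux chart} if $\dlog\xi_z=\omega$ and $\eta_\varphi(\xi_z)-\eta\in E(B)$.
\end{defi}

\begin{prop}\label{Darboux}
There is a cover of $A$ which has a Darboux chart.
\end{prop}

\begin{proof}
Let $B$ be the product of the completions of $A$ at all maximal ideals. The ring $A/p$ is noetherian, so $B/p$ is faithfully flat over it. The Frobenius of $A/p$ is finite, so base change along it commutes with completions and products. Hence $B$ is a cover. It suffices to find, on each factor, a chart with $\dlog\xi_z=\omega$ and with $\eta_\varphi(\xi_z)-\eta$ exact.

A factor has the form $S'[[T_1,\dots,T_d]]$, where $S'$ is a local extension of $S$. After a linear change of variables, $\omega$ equals $\sum_i dT_i\wedge dT_{n+i}$ at $T=0$. By Lemma \ref{changeFrob}, replacing $\eta$ with $\eta-K\omega$, we may assume that $\varphi(T_i)=T_i^p$. Give $T_i$ and $dT_i$ weight $1$. Then $\varphi^*$ multiplies weights by $p$.

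Start with $z_i=1+T_i$ and consider the form $\eta-\eta_\varphi(\xi_z)$. Its differential has weights at least $3$. Its components of weights $1$ and $2$ are thus closed, and they are exact because $p$ is odd. Suppose that, modulo exact forms, its lowest component is $\beta$, of weight $N\geq3$. Replace $z_i$ with $z_i(1+v_i)$, where $v_i$ has weight $N-1$. Up to terms of higher weight we have $\ell(1+v_i)=v_i$ and $\ell(z_i)=T_i$. By \eqref{symbol}, the form $\eta_\varphi(\xi_z)$ changes by
\[\sum_{i=1}^n(v_i\,dT_{n+i}-v_{n+i}\,dT_i),\]
plus an exact form of weight $N$, plus terms of higher weight. We choose the $v_i$ so that this sum is $\beta$. The charts and the primitives converge $T$-adically, and in the limit $\eta-\eta_\varphi(\xi_z)$ is exact. It follows that $\omega-\dlog\xi_z$ is fixed by $p^{-2}\varphi^*$. This operator raises weights, so $\omega=\dlog\xi_z$.
\end{proof}

\section{Integrality criteria for $q$-difference equations}\label{SecDifference}

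In this section we fix a chart $w$ of $B$ and use the operators $\theta_i$, $\sigma^u$ and $\varphi=\varphi_w$ attached to it. All products are commutative. We extend $\varphi$ by $\varphi(q)=q^p$, so that $\varphi(\hbar)=p\hbar$ and $\varphi$ commutes with $\sigma^u$. The homomorphism $\ell$ is then defined on $B[[\e]]^\times$, with values in $B[[\e]]$. We extend it to $B^\times\cdot(1+\e B[1/p][[\e]])$ by using the formula $\ell=(1-\varphi/p)\log$ on the second factor. We need the following form of Dwork's lemma.

\begin{lemm}\label{Dwork}
Let $c\in1+\e B[1/p][[\e]]$ be integral modulo $\e^2$. If $\ell(c)$ is integral, then so is $c$.
\end{lemm}

\begin{proof}
Suppose that $c=c'(1+a\e^i+\cdots)$ with $c'$ integral and $i\geq2$. Then
\begin{equation}\label{leadingell}
\ell(1+a\e^i+\cdots)=(a-p^{i-1}\varphi(a))\e^i+\cdots
\end{equation}
is integral. Since $1-p^{i-1}\varphi$ is bijective on $B$ and on $B[1/p]$, we get $a\in B$.
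\end{proof}

A \textit{cocycle} is a family of units $c_u\in B[[\e]]$, for $u\in\Z^d$, with $c_{u+v}=c_u\,\sigma^u(c_v)$. One should think of $c_u$ as $\sigma^u(\psi)/\psi$ for a wave function $\psi$.

Let $h=(h_1,\dots,h_d)$ be units of $B$ with $\sum_i\dlog w_i\wedge\dlog h_i=0$. The matrix $W_{ij}=\theta_i(h_j)/h_j$ is symmetric. We regard it as the Hessian of a formal symbol $W$ with $\theta_iW=\log h_i$, so that derivatives of $W$ of order at least $2$ are elements of $B$. The wave function $e^{W/\hbar}$ gives the rational cocycle
\begin{equation}\label{WKB}
c^0_u=h^u\exp\Big(\sum_{j\geq2}\frac{\hbar^{j-1}}{j!}(u\cdot\theta)^jW\Big).
\end{equation}
Let $k\geq1$ be an integer such that $1/\hbar-1/\e$ is $p$-integral modulo $\e^k$. Its constant term is $1/2$, so one can always take $k=1$.

\begin{prop}\label{existcocycle}
Assume that $\sum_i\ell(h_i)\dlog w_i\in E(B)$. There is a bounded sequence $\beta_j\in\e^kB[1/p][[\e]]$ such that $d\beta_j$ converges and such that
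\[c_u=c_u^0\,\lim_j\exp(\sigma^u\beta_j-\beta_j)\]
is an integral cocycle satisfying $c_{p^ru}(\zeta_r)=\varphi^r(h^u)$ for all $r\geq0$ and $u\in\Z^d$.
\end{prop}

\begin{proof}
Choose $F_j\in B$ with $\theta_iF_j\to\ell(h_i)$. From \eqref{WKB} and the relations $\varphi(\hbar)=p\hbar$ and $\theta_i\varphi=p\varphi\theta_i$, we get
\[\ell(c_u^0)=\lim_j\hbar^{-1}(\sigma^u-1)F_j.\]
Choose $\lambda\in\e^{-1}+\Z_p[[\e]]$ congruent to $1/\hbar$ modulo $\e^k$, and put
\[\beta_j=\sum_{i=0}^j(\varphi/p)^i\big((\lambda-1/\hbar)F_j\big).\]
For $m\geq1$ we have $(\varphi/p)^i(\hbar^mF)=p^{i(m-1)}\hbar^m\varphi^i(F)$, and $d\varphi^i(F)$ is divisible by $p^i$. Hence $\beta_j$ is bounded and $d\beta_j$ converges. So $c_u$ is a well-defined rational cocycle, and
\[\ell(c_u)=\lim_j\lambda\,(\sigma^u-1)F_j.\]
This is integral, because $\sigma^u-1$ is divisible by $\e$. The coefficient of $\e$ in $h^{-u}c_u$ is $\frac12(u\cdot\theta)^2W$. By Lemma \ref{Dwork}, $c_u$ is integral.

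We prove the last assertion by induction on $r$, the case $r=0$ being clear. Let $r\geq1$ and $v=p^{r-1}u$. At $q=\zeta_r$ we have $\sigma^{pv}=\id$, so $\ell(c_{pv})$ vanishes there. At $q=\zeta_{r-1}$ we have $\sigma^v=\id$, so $c_{pv}=c_v^p$ there. Letting $\varphi$ act on $B[\zeta_r]$ through $B$, we obtain
\[c_{pv}(\zeta_r)^p=\varphi\big(c_{pv}(\zeta_{r-1})\big)=\varphi^r(h^u)^p.\]
The group $1+(\zeta_1-1)^2B[\zeta_r]$ has no $p$-torsion, and the ideal $I_r=(p,\e^{2p^{r-1}})$ maps into $(\zeta_1-1)^2B[\zeta_r]$. It thus suffices to show that $c_{p^ru}\equiv h^{p^ru}$ modulo $I_r$.

Modulo $p$, the operator $\sigma^v-1$ is divisible by $\e^{p^{r-1}}$. Hence $\sigma^{jv}\equiv1+j(\sigma^v-1)$ modulo $I_r$. As $p$ divides $\sum_{j=0}^{p-1}j$, this gives
\[c_{pv}=\prod_{j=0}^{p-1}\sigma^{jv}(c_v)\equiv c_v^p\pmod{I_r}.\]
The required congruence follows by induction on $r$, starting from $c_u\equiv h^u$ modulo $\e$.
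\end{proof}

The next result shows that the values at roots of unity leave little freedom.

\begin{prop}\label{uniquecocycle}
Let $i\geq2$ and let $c$ be a cocycle of the form $c_u=1+\e^i\alpha(u\cdot\theta)+\cdots$, with $\alpha\in\Omega^1(B)$. Assume that $c_{p^ru}(\zeta_r)=1$ for all $r$ and $u$. Then $\alpha\in E(B)$.
\end{prop}

\begin{proof}
The family $l_u=\ell(c_u)$ is an additive cocycle. The series $l_{p^ru}$ vanishes at $\zeta_0,\dots,\zeta_r$, so it is divisible by $q^{p^r}-1$. Therefore $l$ induces a cocycle of the finite group $(\Z/p^r)^d$ with values in $B[q]/(q^{p^r}-1)$. By \eqref{grading}, this module is a sum of modules induced from torsion free trivial modules over subgroups. By Shapiro's lemma its first cohomology vanishes. We thus find $g_r=\sum_jg_{r,j}\e^j\in B[[\e]]$ with
\[l_u\equiv(\sigma^u-1)g_r\pmod{q^{p^r}-1}.\]
In particular $(\sigma^u-1)g_r\to l_u$ as $r\to\infty$.

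For $g\in B$ we have $(\sigma^u-1)g=\e(u\cdot\theta)g+\cdots$, and this series tends to zero when $dg$ does. By induction on $j$, we get $dg_{r,j}\to0$ for $j<i-1$. By \eqref{leadingell}, we then get
\[dg_{r,i-1}\longrightarrow\alpha-p^{i-2}\varphi^*\alpha.\]
So this form lies in $E(B)$. The operator $\varphi^*$ is divisible by $p$ on $1$-forms and preserves the closed subgroup $E(B)$. Summing a geometric series gives $\alpha\in E(B)$.
\end{proof}

\section{Quantization of changes of chart}\label{SecChange}

In this section we attach a quantum torus to each Darboux chart. We show that it is independent of the chart, up to an equivalence which is unique modulo $G_\infty$. We fix a Tate symplectic form $(\omega,\eta)$ on $A$.

\begin{defi}
A \textit{marking} of a star product on $B$ consists, for each $r\geq1$, of a ring homomorphism $\Fr_r$ from $A$ to the center of $(B[\zeta_r],\star)$ which extends $\varphi^r$ on $S$ and satisfies $\Fr_r(f)\equiv f^{p^r}$ modulo $\zeta_r-1$. A \textit{marked equivalence} is an equivalence which carries one marking to the other.
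\end{defi}

\begin{rem}\label{unramified}
Two homomorphisms from an extension of $A$ to the center of $(B[\zeta_r],\star)$ are equal if they agree on $A$ and modulo $\zeta_r-1$. Indeed, extensions are formally unramified modulo each $p^m$.
\end{rem}

\begin{cons}
Let $z=(x,y)$ be a Darboux chart of $B$. By Remark \ref{monomials}, the formula
\[x^sy^t\star x^{s'}y^{t'}=q^{(t\cdot s'-s\cdot t')/2}\,x^{s+s'}y^{t+t'}\]
defines a star product on $B$, which we denote by $Q_z$. Rationally, it is the Moyal product in the coordinates $\log z$. By \eqref{grading}, at $q=\zeta_r$ we have $f\star g=fg=g\star f$ for all $f\in\varphi_z^r(B)$. We mark $Q_z$ by the restrictions of the maps $\varphi_z^r$ to $A$.
\end{cons}

\begin{prop}\label{automorphisms}
The group of marked self-equivalences of $Q_z$ is $G_\infty(B)$.
\end{prop}

\begin{proof}
Inner automorphisms fix the center of $B[\zeta_r]$, and so do their limits. Hence elements of $G_\infty(B)$ are marked. Conversely, let $\gamma=\id+\e^iv+\cdots$ be marked. By Lemma \ref{torsor}(1) and induction on $i$, it suffices to prove that $\iota_v\omega\in E(B)$.

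We convert $\gamma$ into a commutative cocycle. For $u=(t,s)\in\Z^n\times\Z^n$, define operators on $Q_z$ by
\[\rho(x^sy^t)m=x^s\star m\star\gamma(y^t),\qquad H^um=y^t\star m\star\gamma(x^s).\]
By Remark \ref{monomials}, $\rho$ extends to an action of the commutative ring $B[[\e]]$, and
\[H^{u+u'}=H^uH^{u'},\qquad H^u\rho(f)=\rho(\sigma^uf)H^u.\]
The map $f\mapsto\rho(f)1$ is bijective, since it is the identity modulo $\e$. The equation $H^u1=\rho(c_u^\gamma)1$ therefore defines a cocycle $c^\gamma$ for the chart $z$.

By Remark \ref{unramified}, $\gamma$ fixes the central elements $z_j^{p^r}$ at $q=\zeta_r$. Hence $c^\gamma_{p^ru}(\zeta_r)=(x^sy^t)^{p^r}$, independently of $\gamma$. Comparing the defining equations for $\gamma$ and for the identity modulo $\e^{i+1}$, we find
\[c_u^\gamma/c_u^{\id}=1+\e^i\big(x^{-s}v(x^s)-y^{-t}v(y^t)\big)+\cdots=1+\e^i(\iota_v\omega)(u\cdot\theta)+\cdots.\]
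Proposition \ref{uniquecocycle} applies to this ratio and gives the result.
\end{proof}

We say that two Darboux charts $z=(x,y)$ and $z'=(x',y')$ are \textit{transverse} if $w=(x,y')$ is a chart. In that case we put $h=(y,x')$, so that
\begin{equation}\label{graph}
\xi_z-\xi_{z'}=\sum_iw_i\wedge h_i.
\end{equation}
We use the notation of Section \ref{SecDifference} for $w$ and $h$. Let $J=\det(W_{i,n+j})_{1\leq i,j\leq n}$. This is the unit such that $\bigwedge_i\dlog z_i=J\bigwedge_i\dlog w_i$.

\begin{cons}\label{bimodule}
Let $z,z'$ be transverse. Let $c$ be a rational cocycle such that $h^{-u}c_u$ is $1$ modulo $\e$ and has coefficients that are polynomial in $u$. Put
\[H^u=c_u\,(\sigma^uJ/J)^{1/2}\,\sigma^u,\]
where the square root is $1$ modulo $\e$. These operators satisfy $H^{u+u'}=H^uH^{u'}$ and $H^uw_i=q^{u_i}w_iH^u$. The formulas
\[(x^sy^t)\cdot m=q^{s\cdot t/2}x^sH^{(t,0)}m,\qquad m\cdot(x'^sy'^t)=q^{s\cdot t/2}y'^tH^{(0,s)}m\]
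extend to series of bidifferential operators by Remark \ref{monomials}. They make $B[1/p][[\e]]$ into a $(Q_z,Q_{z'})$-bimodule, since the axioms hold on monomials. Modulo $\e$ both actions are given by multiplication. There is thus a unique isomorphism $\tau(c)$ from $Q_{z'}$ to $Q_z$, with rational coefficients, such that
\[1\cdot f=\tau(c)(f)\cdot1.\]
It is a series of differential operators, and it is integral if $c$ is.
\end{cons}

\begin{lemm}\label{firstorder}
If $c\equiv c^0$ modulo $\e^2$, then $\tau(c)\equiv\id$ modulo $\e^2$.
\end{lemm}

\begin{proof}
Let $\dv$ be the divergence for the Liouville volume form $J\bigwedge_i\dlog w_i$. Modulo $\e^2$ we have $H^u1=h^u\big(1+\frac\e2(u\cdot\theta)\log(Jh^u)\big)$. Testing on monomials gives
\[f\cdot1\equiv f+\frac\e2\dv\Big(\sum_{i\leq n}\{f,\log w_i\}\theta_i\Big),\qquad 1\cdot f\equiv f-\frac\e2\dv\Big(\sum_{i>n}\{f,\log w_i\}\theta_i\Big).\]
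The difference is $\frac\e2\dv\{f,-\}=0$.
\end{proof}

\begin{prop}\label{transition}
Let $z,z'$ be Darboux charts of $B$. There is a marked equivalence $\tau:Q_{z'}\to Q_z$. If the charts are transverse, then $\tau\in G_k(B)\,\tau(c^0)$ for every $k$ as in Section \ref{SecDifference}.
\end{prop}

\begin{proof}
Assume first that the charts are transverse. The element $\xi=\xi_z-\xi_{z'}$ satisfies $\dlog\xi=0$ and $\eta_\varphi(\xi)\in E(B)$. By Lemma \ref{changeFrob} and \eqref{graph},
\[\eta_{\varphi_w}(\xi)=-\sum_i\ell(h_i)\dlog w_i\in E(B).\]
Let $c$ be the cocycle of Proposition \ref{existcocycle}. By Lemma \ref{firstorder}, $\tau=\tau(c)$ is an equivalence.

Consider the integral bimodule at $q=\zeta_r$. Multiplication by $\varphi_w^r(f)$ commutes with $w_i$ and $H^u$, hence with both actions. We claim that it coincides with the left action of $\varphi_z^r(f)$. As functions of $f$, these are two homomorphisms from $B$ to a commutative ring of operators. They agree modulo $\zeta_r-1$, on $S$ and on the $x_i$. They agree on the $y_i$ because, by Proposition \ref{existcocycle}, $H^{p^ru}$ is multiplication by $\varphi_w^r(h^u)$. Since $z$ is a chart, they are equal. The same argument applies to the right action of $\varphi_{z'}^r(f)$. Hence $1\cdot\varphi_{z'}^r(f)=\varphi_z^r(f)\cdot1$, and $\tau$ is marked.

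Multiplying $c^0_u$ by $\exp(\sigma^u\beta_j-\beta_j)$ amounts to replacing the generator $1$ of the bimodule of $c^0$ with $e^{\beta_j}$. Write $e^{\beta_j}=b_j\cdot1$. The sequence $b_j$ is bounded and is $1$ modulo $\e^k$, and $\tau=\lim_j\Ad(b_j)\,\tau(c^0)$. This proves the last assertion for this $\tau$. By Proposition \ref{automorphisms} it then holds for every marked equivalence.

In general, note that replacing a pair $(x_i',y_i')$ with $(y_i',x_i'^{-1})$ changes neither $\xi_{z'}$ nor the marked star product $Q_{z'}$. A Lagrangian subspace of a symplectic vector space is transverse to one of the $2^n$ coordinate Lagrangian subspaces. So the charts can be made transverse Zariski locally on $\operatorname{Spec}B/p$. We obtain a marked equivalence over a cover of $B$. By Proposition \ref{automorphisms} and Lemma \ref{torsor}(3), there is one over $B$.
\end{proof}

\section{Main results in the $p$-adic case}\label{SecPadic}

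In this section we glue the quantum tori of the previous section, first over $A$ and then over a formal scheme.

\begin{defi}\label{defcyc}
A \textit{cyclotomic quantization} of $(A,\omega,\eta)$ is a marked star product on $A$ which, over some cover, admits a marked equivalence with $Q_z$ for some Darboux chart $z$.
\end{defi}

\begin{theo}\label{mainpadic}
Let $(\omega,\eta)$ be a Tate symplectic form on $A$. Then $(A,\omega,\eta)$ has a cyclotomic quantization. It is unique up to marked equivalence, and its group of marked self-equivalences is $G_\infty(A)$.
\end{theo}

\begin{proof}
By Proposition \ref{Darboux} there is a cover $B$ with a Darboux chart $z$. Let $Q=Q_z$. By Proposition \ref{transition} there is a marked equivalence $\tau$ between its two pullbacks to $B_{[1]}$.

Suppose that $\tau=\id+\e^i\tau_i+\cdots$, with $i\geq2$. Over $B_{[2]}$, the composite $\tau_{01}\tau_{12}\tau_{02}^{-1}$ is a marked self-equivalence equal to $\id+\e^i\delta\tau_i+\cdots$. Identify vector fields with $1$-forms by means of $\omega$. By Proposition \ref{automorphisms} and Lemma \ref{torsor}(1), $\delta\tau_i$ is a \v Cech cocycle with values in $E$. By Lemma \ref{acyclic} it equals $\delta\alpha$ for some $\alpha\in E(B_{[1]})$. Composing $\tau$ with an element of $G_\infty(B_{[1]})$ with leading form $-\alpha$, we may assume that $\delta\tau_i=0$. Then $\tau_i=\delta D$ with $D\in\Diff(B)$, again by Lemma \ref{acyclic}. We transport $Q$, its marking and $\tau$ along $\id\pm\e^iD$. With the appropriate sign, the new $\tau$ is the identity modulo $\e^{i+1}$.

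This process converges $\e$-adically, hence also at each $\zeta_r$. The limit is a marked star product on $B$, equivalent to $Q_z$, whose two pullbacks are equal. Its coefficients are therefore defined over $A$, and its maps $\Fr_r$ take values in $A[\zeta_r]$. This proves existence.

By Proposition \ref{transition}, two cyclotomic quantizations admit a marked equivalence over a common cover. By Proposition \ref{automorphisms} and Lemma \ref{torsor}(3), they admit one over $A$. The last assertion follows from Proposition \ref{automorphisms} and Lemma \ref{torsor}(2).
\end{proof}

By Remark \ref{unramified}, the marking extends to every affine open formal subscheme: the maps $\varphi_z^r$ define it over a cover, and it descends. So cyclotomic quantizations and marked equivalences can be restricted to such subschemes.

For the rest of this section let $S=W(\kk)$. Let $X$ be a separated, quasi-compact smooth formal scheme over $S$, with special fiber $X_0$ and a symplectic form $\omega$. A \textit{Tate structure} on $\omega$ consists of pairs $(\varphi_a,\eta_a)$ as above on the members of an affine open covering, such that $\eta_b\equiv\eta_a-K\omega$ modulo $E$ locally on the overlaps. Here $K$ is the map constructed in Lemma \ref{changeFrob} for $\varphi_a,\varphi_b$ and some local chart. By that lemma, the two notions of Darboux chart agree on an overlap.

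\begin{theo}\label{mainglobal}
Assume that $\omega$ has a Tate structure and that $H^i(X_0,d\Oo_{X_0})=0$ for $i=1,2$. Then the cyclotomic quantizations of the affine open subsets glue to a sheaf of $S[[q-1]]$-algebras on $X$, together with the maps $\Fr_r$.
\end{theo}

\begin{proof}
The kernel of $d$ on $\Oo_X/p^m$ is the sheaf of Witt vectors $W_m\Oo_{X_0}$, embedded by $(a_j)\mapsto\sum_jp^j\tilde a_j^{p^{m-j}}$ \cite[III.1]{IR}. This embedding carries the $V$-adic filtration to the $p$-adic one and induces powers of Frobenius on the graded pieces. Hence $d(\Oo_X/p^m)$ is an iterated extension of copies of $\Oo_{X_0}/\Oo_{X_0}^p=d\Oo_{X_0}$, and its cohomology vanishes in degrees $1$ and $2$. By \eqref{coherent}, this cohomology is computed by the \v Cech complex of a finite affine covering. Passing to the limit, the \v Cech complex of $E$ is exact in degree $2$.

Choose cyclotomic quantizations on the members of the covering and marked equivalences $\tau_{ab}$ on the overlaps. The composites $\tau_{ab}\tau_{bc}\tau_{ac}^{-1}$ lie in $G_\infty$, and their leading forms constitute a $2$-cocycle with values in $E$. By Lemma \ref{torsor}(1), we can modify the $\tau_{ab}$ order by order so that the cocycle condition holds.
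\end{proof}

\begin{example}
The cohomological hypothesis holds if Frobenius is bijective on $H^i(X_0,\Oo)$ for $i=1,2,3$. In particular it holds if these groups vanish, or if $X_0$ is proper and ordinary. For instance, let $X$ be the canonical lift of an ordinary abelian variety over an algebraically closed field. It has a global lift of Frobenius and a basis of invariant $1$-forms fixed by $p^{-1}\varphi^*$. Every symplectic form on $X_0$ with $\Car\omega=\omega$ thus lifts to a Tate form with $\eta=0$, and the theorem applies.
\end{example}

The Tate condition implies that $\Car\omega=\omega$ modulo $p$. This much is necessary for a marking to exist, as the following analogue of \cite[Theorem 1.11]{BK08} shows.

\begin{prop}\label{converse}
Let $\omega$ be any symplectic form on $A$ and let $\star$ be a star product. Assume that every $p$-th power in $A/p$ lifts to a central element of $(A[\zeta_1],\star)$. Then $\Car\omega=\omega$ on $A/p$.
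\end{prop}

\begin{proof}
Let $\varpi=\zeta_1-1$, so that $p\equiv-\varpi^{p-1}$ modulo $\varpi^p$. For $a\in A[\zeta_1]$, let $L$ and $R$ be the left and right multiplications by $a$, and let $v=\{a,-\}$ on $A/p$. Expanding $L^p=(R+(L-R))^p$ gives
\[L^p-R^p\equiv\varpi^p(v^p-a^{p-1}v)\pmod{\varpi^{p+1}}.\]
Write $a^{\star p}=c+\varpi^jf$ with $c$ central. If $j<p-1$, the congruence shows that $df=0$ modulo $\varpi$. Then $f$ is a $p$-th power modulo $\varpi$, and we can increase $j$. For $j=p-1$ we obtain $v^p-a^{p-1}v=\{f,-\}$, that is, $\iota_{v^p}\omega=a^{p-1}da+df$.

Cartier's formula reads $\iota_v\Car\omega=\Car(\iota_{v^p}\omega-\mathcal{L}_v^{p-1}\iota_v\omega)$, where $\mathcal{L}_v$ is the Lie derivative (see \cite[Section 2]{BK08}). Here $\mathcal{L}_v\,da=0$, so $\iota_v\Car\omega=da=\iota_v\omega$. The result follows because Hamiltonian vector fields span the tangent sheaf.
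\end{proof}

\section{Main results in the integral case}\label{SecIntegral}

In this section we compare the cyclotomic quantizations with Fedosov's quantization, and we assemble them over all odd primes. We change notation. Now $S$ is a smooth $\Z[1/2]$-algebra and $A$ is a smooth $S$-algebra with a symplectic form $\omega$. We may assume that the relative dimension $d\geq2$ is constant. We assume that, for each odd prime $p$, the form $\omega$ is a Tate form on the completion $A_p$, for some lifts of Frobenius. We fix a cyclotomic quantization $\star_p$ of $A_p$.

\subsection{Comparison with Fedosov's quantization}

Choose a torsion free symplectic connection $\nabla$ on $A\otimes\Q$. We recall what we need from \cite[Sections 3 and 4]{Fed}. The recursions given there are algebraic and apply over any $\Q$-algebra. They define a star product $\star_\nabla$ on $(A\otimes\Q)[[\hbar]]$, whose Weyl curvature has no terms of higher order. In additive Darboux coordinates, such as $\log z$, the Christoffel symbols of $\nabla$ form a symmetric tensor $\Gamma$ with three indices. The recursions then also provide an isomorphism $U_z$ from the Moyal product to $\star_\nabla$.

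The coefficients of $\star_\nabla$ and $U_z$ are universal polynomials over $\Q$ in $\Gamma$ and its derivatives. These formulas are equivariant under the linear symplectic group. They are homogeneous of weight $0$ when $\Gamma$ and the coordinate derivations have weight $1$ and $\hbar$ has weight $-2$. The coefficient of $\hbar$ in $U_z$ is a vector field depending linearly and equivariantly on $\Gamma$, so it is zero.

To study a change of chart we use the universal algebra
\[\Jj=\Q\big[\theta^IW\ (|I|\geq2),\ \theta^I\Gamma\ (|I|\geq0)\big][J^{-1}],\]
with its $d$ commuting derivations $\theta_i$. Here $J=\det(\theta_i\theta_{n+j}W)_{i,j\leq n}$. We give $\theta^IW$ weight $|I|-2$ and $\theta^I\Gamma$ weight $|I|+1$. The next lemma is a variant of the exactness of the variational complex \cite{And}.

\begin{lemm}\label{Poincare}
Let $\alpha_1,\dots,\alpha_d\in\Jj$ be homogeneous of weight $m\geq2$, with $\theta_i\alpha_j=\theta_j\alpha_i$. Then $\alpha_i=\theta_if$ for some $f\in\Jj$ of weight $m-1$.
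\end{lemm}

\begin{proof}
Let $\Jj'$ be obtained by adjoining the variables $W$ and $W_j=\theta_jW$, and let $(\Omega^s,d_V)$ be the de Rham complex of $\Jj'$ over $\Q$. The module $\Omega^1$ is free over the ring of operators $\Jj'[\theta]$, and $\Omega^2$ is a direct summand of the free module $\Omega^1\otimes\Omega^1$. Filtering by order, we see that the Koszul complex of the $\theta_i$ acting on $\Omega^1$ or $\Omega^2$ is exact in degrees less than $d$.

Hence $d_V\alpha_i=\theta_i\mu$ for some $\mu\in\Omega^1$ of weight $m-1$. We have $d_V\mu=0$, since $d_V\mu$ is killed by all $\theta_i$. As $m-1\neq0$, contracting with the Euler derivation gives $f\in\Jj'$ of weight $m-1$ with $\mu=d_Vf$. Then $\alpha_i-\theta_if$ is a constant of non-zero weight, so it vanishes.

An element of $\Jj'$ killed by all $\theta_i$ is killed by $d_V$, so it is a constant. We have $[\partial_W,\theta_i]=0$ and $[\partial_{W_j},\theta_i]=\delta_{ij}\partial_W$. It follows successively that $\partial_Wf$ and $\partial_{W_j}f$ are constants of non-zero weight. So they vanish and $f\in\Jj$.
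\end{proof}

\begin{prop}\label{comparison}
For each odd $p$ there is a rational equivalence $V_p:\star_\nabla\to\star_p$ over $A_p$. These can be chosen so that, for each $k$, the equivalence $V_p$ is integral modulo $\e^k$ for all but finitely many $p$.
\end{prop}

\begin{proof}
Let $z,z'$ be transverse Darboux charts. The coordinate derivations of both charts are combinations of those of $w$, with coefficients given by elements of $\Jj$ of weight $0$. The Christoffel symbols in both charts are given by elements of weight $1$. Thus $U_z$ and $U_{z'}$ are specializations of isomorphisms of star products on $\Jj[[\hbar]]$, homogeneous of weight $0$. The same holds for $\tau(c^0)$. Indeed, Construction \ref{bimodule} and Lemma \ref{firstorder} make sense in the differential algebra $\Jj[w^{\pm1},h^{\pm1}]$, and by \eqref{WKB} the resulting operators are homogeneous with coefficients in $\Jj$.

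The composite $U_z^{-1}U_{z'}\tau(c^0)^{-1}$ is therefore a homogeneous automorphism of the Moyal product on $\Jj[[\hbar]]$, equal to the identity modulo $\hbar^2$. Its leading form in degree $i\geq2$ is closed and has coefficients of weight $2i-1$. By Lemma \ref{Poincare}, it is the leading form of a homogeneous automorphism $\Ad(1+\hbar^{i-1}f)$. By induction there is a universal element $b\in1+\hbar\Jj[[\hbar]]$ with
\begin{equation}\label{universal}
U_z^{-1}U_{z'}=\Ad(b)\,\tau(c^0).
\end{equation}

The connection $\nabla$ is integral at all but finitely many primes. Modulo a fixed power of $\e$, only finitely many primes occur in the denominators of $1/\hbar-1/\e$ and of the universal formulas for $U_z$ and $b$. We can therefore choose integers $k(p)\geq1$, tending to infinity with $p$, such that these three series are integral modulo $\e^{k(p)}$, for all choices of charts on extensions of $A_p$.

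Fix $p$ and let $k=k(p)$. By \eqref{universal} and Proposition \ref{transition}, every marked equivalence $\tau:Q_{z'}\to Q_z$ satisfies
\begin{equation}\label{coset}
U_z^{-1}U_{z'}\in G_k\,\tau.
\end{equation}
This remains true when the charts are not transverse. Indeed, the assertion is local by Lemma \ref{torsor}(2), and the linear changes of $\log z'$ used in Proposition \ref{transition} do not affect $U_{z'}$.

Let $V:Q_z\to\star_p$ be a marked equivalence over a cover $B$ of $A_p$. Denote the two pullbacks of $(z,V)$ to $B_{[1]}$ by $(z,V)$ and $(z',V')$. Applying \eqref{coset} to $\tau=V^{-1}V'$ shows that $VU_z^{-1}$ and $V'U_{z'}^{-1}$ differ by an element of $G_k$. By Lemma \ref{torsor}(3), $V_p=\gamma VU_z^{-1}$ is defined over $A_p$ for some $\gamma\in G_k(B)$. It is integral modulo $\e^k$.
\end{proof}

\subsection{Integral star products}

\begin{theo}\label{mainintegral}
Let $S$ be a smooth $\Z[1/2]$-algebra, let $A$ be a smooth $S$-algebra and let $\omega\in\Omega^2_{A/S}$ be a symplectic form which is a Tate form at every odd prime. Then the Fedosov star product of $A\otimes\Q$, with $\hbar=\log q$, is equivalent to a star product $\star$ defined on $A[[q-1]]$. For every odd $p$, the completion of $\star$ is equivalent to the cyclotomic quantization of $A_p$.
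\end{theo}

\begin{proof}
We construct a series $V=\id+\sum_{i\geq2}\e^iD_i$, with $D_i\in\Diff(A)\otimes\Q$, such that $V_pV^{-1}$ is integral for all odd $p$. Suppose that this holds modulo $\e^i$. By Proposition \ref{comparison}, the coefficient of $\e^i$ in $V_pV^{-1}$ is integral for all but finitely many $p$. These coefficients define an element of
\[\bigoplus_{p\neq2}\Diff(A_p)[1/p]\big/\Diff(A_p)=(\Diff(A)\otimes\Q)\big/\Diff(A).\]
Adding a representative of this element to $D_i$ gives integrality modulo $\e^{i+1}$.

Let $\star$ be the transport of $\star_\nabla$ along $V$. It is defined over $A\otimes\Q$. For each odd $p$ it is also the transport of $\star_p$ along the integral equivalence $VV_p^{-1}$. Its coefficients are thus integral at all odd primes, so they are defined over $A$.
\end{proof}

\begin{theo}\label{mainK2}
Let $R$ be a commutative ring in which $2$ is invertible and let $A$ be a smooth $R$-algebra. Let $\kappa\in K_2(A)$ and assume that $\omega=\dlog\kappa\in\Omega^2_{A/R}$ is symplectic. Then $(A,\omega)$ has a star product over $R[[q-1]]$.
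\end{theo}

\begin{proof}
Since $K_2$ commutes with filtered colimits, the data descend to a finitely generated $\Z[1/2]$-algebra. Star products are stable under base change, so we may assume that $R=S/I$, with $S$ a polynomial ring over $\Z[1/2]$ in finitely many variables. By a theorem of Arabia \cite{Ara}, every smooth $S/I$-algebra is the reduction of a smooth $S$-algebra. Let $\tilde A$ be such a lift of $A$.

After inverting $1+I\tilde A$, the ideal $I\tilde A$ lies in the Jacobson radical, and reduction modulo such an ideal is surjective on $K_2$. Inverting a single element of $1+I\tilde A$, we may therefore assume that $\kappa$ lifts to $\tilde\kappa\in K_2(\tilde A)$ and that $\dlog\tilde\kappa$ is symplectic. By Proposition \ref{K2Tate} it is a Tate form at every odd prime. Theorem \ref{mainintegral} gives an $S$-linear star product on $\tilde A$, which we reduce modulo $I$.
\end{proof}

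\begin{coro}\label{corolog}
Let $X_0$ be a smooth variety over a perfect field of odd characteristic, and let $\omega$ be a symplectic form with $\Car\omega=\omega$. Then every point of $X_0$ has a Zariski neighbourhood on which $\omega$ has a star product, to all orders.
\end{coro}

\begin{proof}
A closed $2$-form fixed by the Cartier operator is a sum of forms $\dlog f\wedge\dlog g$ locally for the étale topology \cite[0.2.4]{Ill}. The same then holds locally for the Zariski topology \cite[Theorem 1.2]{Mor}. Theorem \ref{mainK2} applies to the corresponding sum of symbols.
\end{proof}

\end{document}
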